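% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\NoBlackBoxes
\def\LL{\Bbb L}
\def\ZZ{\Bbb Z}
\def\RR{\Bbb R}
\def\sgn{\operatorname{sign}}

\topmatter
\title
Exotic generalized $3$-manifolds and periodic surgery
\endtitle

\abstract
We construct compact generalized $3$-manifolds, in the sense of Wilder and Borel, with any prescribed Quinn index in $1+8\ZZ$. Hence exotic generalized manifolds exist in dimension $n$ if and only if $n\geq 3$. The examples are inverse limits of Dehn surgeries and are not asserted to be ANR's. They cannot be resolved, even locally, stably and by acyclic maps. We also prove a $3$-dimensional homological version of the existence theorem of Bryant, Ferry, Mio and Weinberger. It implies that every finitely presented orientable $PD_3$-group satisfying the Farrell-Jones conjecture acts freely and cocompactly on an acyclic generalized $3$-manifold.
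\endabstract
\endtopmatter

\document

\head \S 1. Introduction\endhead

Let $V$ be a generalized $n$-manifold. We use this term in its original sense (cf. \cite{Wil}, \cite{Bor}): $V$ is a cohomology $n$-manifold over $\ZZ$, which we take to be separable metric of covering dimension $n$. The locally contractible ones are the ENR homology manifolds. A proper surjection is called acyclic if its point inverses have the \v Cech cohomology of a point. Cell-like maps, and in particular resolutions by manifolds, are acyclic.

Quinn \cite{Qu1} assigned to a connected ENR homology manifold an index in $1+8\ZZ$, which equals $1$ if a resolution exists. It comes from the factor $\ZZ$ in $\LL_0=\ZZ\times G/TOP$, where $\LL$ is the periodic surgery spectrum. Manifolds do not see this factor. This is why Hegenbarth and Repov\v s \cite{HR} identify the controlled structure set with only a subgroup $H^+_{n+1}(B,K,\LL)$ of $H_{n+1}(B,K,\LL)$. Bryant, Ferry, Mio and Weinberger \cite{BFMW} realized the missing factor for $n\geq 6$ by exotic homology manifolds, i.e. ones of index $\neq 1$. An extension to $n=5$ was announced by Ferry and Johnston (cf. \cite{Qu2, \S 8}). For $n\leq 2$ all generalized manifolds are manifolds (cf. \cite{Wil}).

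The construction of \cite{BFMW} depends on the Whitney trick and on approximation by $UV^1$-maps, and neither is available in dimension $3$. Quinn asked whether exotic homology manifolds exist in dimensions $4$ and $3$ (\cite{Qu2, Problems 8.2 and 8.3}, posed for ENR's). To our knowledge no example was known in either dimension, with or without local contractibility. For instance, the non-ANR generalized $3$-manifolds of Jakobsche \cite{Jak} map acyclically onto manifolds. A consequence of our main result is the following.

\proclaim{Theorem 1}
There is a compact generalized $3$-manifold $Y$ with the cohomology of $S^3$ such that:
\roster
\item"(I)" for every $m\geq 0$, there is no acyclic map, in either direction, between a nonempty open subset of $Y\times\RR^m$ and a topological manifold;
\item"(II)" $Y$ contains no $2$-disk, and no nonempty open subset of $Y$ embeds in a $4$-manifold.
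\endroster
\endproclaim

The main result concerns the index $i(V)\in\ZZ$, which we define in \S 2 for all connected orientable generalized manifolds. It is the degree zero part of the $L$-class. For ENR's this is the usual description of Quinn's index (cf. \cite{BFMW}, \cite{Ran2, \S 25}).

\proclaim{Theorem 2}
For every $k\in\ZZ$ there is a compact generalized $3$-manifold $Y$ with the cohomology of $S^3$ and with $i(Y)=1+8k$.
\endproclaim

The iterated suspensions of $Y$ are generalized manifolds of the same index. So exotic generalized $n$-manifolds exist exactly for $n\geq 3$. The method also realizes prescribed homology types.

\proclaim{Theorem 3}
Let $X$ be a finite connected oriented $3$-dimensional Poincar\'e complex with fundamental group $\pi$, where $\widetilde K_0(\ZZ\pi)=0$. Suppose that the surgery obstruction of some degree one normal map $M\to X$ lies in the image of the periodic assembly map
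$$H_3(X,\LL)\to L_3^h(\ZZ\pi).$$
Then there are a compact generalized $3$-manifold $Y$ and a map $Y\to X$ inducing an isomorphism $H^*(X;\ZZ\pi)\cong H^*(Y;\ZZ\pi)$.
\endproclaim

\proclaim{Corollary}
Every finitely presented orientable $PD_3$-group which satisfies the Farrell-Jones conjecture in $K$- and $L$-theory acts freely, properly and cocompactly on an acyclic generalized $3$-manifold.
\endproclaim

If the surgery obstruction vanishes, one can take $Y$ to be a manifold (\cite{FQ, 11.3A}). Ferry, L\"uck and Weinberger \cite{FLW} proved that this can be arranged for hyperbolic $PD_3$-groups. Theorem 3 needs only the periodic condition, as does the existence theorem of \cite{BFMW} for $n\geq 6$.

We do not claim that our spaces are locally contractible. Thus Quinn's two problems are answered here for generalized manifolds in the original sense, but not for ENR's.

We prove Theorem 2 in \S 5 and Theorem 3 in \S 6. Theorem 1 follows from Theorem 2 with $k\neq 0$. Indeed, by Proposition 2 below the index is local, equals $1$ for manifolds, and is preserved both by acyclic maps and by passage to a hypersurface. For the Corollary, the Farrell-Jones conjecture gives $\widetilde K_0(\ZZ\pi)=0$, a finite model $X$ for $B\pi$, and surjectivity of assembly. A normal map exists by \cite{FLW, \S 3}. The $\pi$-cover of $Y$ then has the compactly supported cohomology of $\RR^3$, so it is acyclic by duality.

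The idea of the construction is as follows. To a triangulated $4$-manifold $W$ and an even unimodular form $E$ we attach a symmetric matrix $\lambda$ which represents $E\otimes[W]$ locally. We then build, one layer of $2$-handles at a time, an open $4$-manifold $W$ whose intersection matrix is its own matrix $\lambda$. Attaching $3$-cells along the basis spheres gives a mapping telescope with limit $Y$, and $[Y]=[W]-E\otimes[W]$. Realizing the same $L$-class at finer and finer scales is the idea of \cite{BFMW}. Here the only geometric operation needed is prescribing linking numbers.

\head \S 2. The index of a generalized manifold\endhead

Cohomology is \v Cech cohomology. An oriented generalized $n$-manifold is a locally compact separable metric space $V$ with $\dim V\leq n$, together with a homomorphism $\deg:H^n_c(V)\to\ZZ$, such that:
\roster
\item"(G1)" $\deg$ is onto on $H^n_c(U)$ for every nonempty open set $U$;
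\item"(G2)" every open neighborhood $U$ of a point contains another one, $U'$, such that $H^q_c(U')\to H^q_c(U)$ is zero for $q\neq n$ and kills the kernel of $\deg$ for $q=n$.
\endroster
Such a space is cohomologically locally connected and satisfies Poincar\'e duality. In particular, $\deg$ is an isomorphism for connected open sets (cf. \cite{Bor, Ch. I}, \cite{Bre, V.16}).

Let $A$ be the limit of a sequence of compact polyhedra and maps $f_j:Z_{j+1}\to Z_j$, with $Z_0$ a point. Let $P_j$ be the union of the mapping cylinders of $f_0,\dots,f_{j-1}$, and let $P=\bigcup P_j$ be the telescope. The inverse limit of the cylinder retractions $P_{j+1}\to P_j$ is a compactification $\overline P=P\cup A$, with retractions $r_j:\overline P\to P_j$. It is an absolute retract containing $A$ as a $Z$-set (cf. \cite{Kra}). So a map $A\to A'$ extends to $\overline P\to\overline P'$ with $P$ going into $P'$, uniquely up to homotopy of the same kind.

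For an open set $O\subset Z_j$ let $T(O)=r_j^{-1}(O)\setminus P_j$. By continuity $H^*_c(T(O))=0$. Moreover, $(T(O)\cap P)\cup O$ deforms to $O$. Taking $O$ contractible we obtain, at each point of $A$:
\roster
\item"(P1)" there is a basis of open neighborhoods $U$ in $\overline P$ for which the map $\delta:H^q_c(U\cap A)\to H^{q+1}_c(U\cap P)$ is an isomorphism;
\item"(P2)" each neighborhood $U$ contains another one, $U'$, such that the inclusion $U'\cap P\to U\cap P$ is null-homotopic.
\endroster

A countable family of subsets of $\overline P$ is {\it null} if the diameters tend to $0$. We consider real vector spaces with bases located at locally finite families of points of $P$. A matrix is {\it controlled} if the pairs of points carrying its nonzero entries form a null family. For an open set $V\subset A$, identify matrices which agree near $V$, and let $h_n(V)$ be the group $L^{-\infty}_{n+1}$ of the resulting category of germs.

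By Carlsson and Pedersen \cite{CP, \S\S 1, 4, 5}, $h_*(V)$ is the reduced Steenrod homology of the one-point compactification $V^+$, with coefficients in the $L$-spectrum of $\RR$. In particular, it is a homotopy functor of $V^+$, it has exact sequences for closed subsets, and $h_n(\RR^n)\cong\ZZ$. The connecting homomorphism sends a Poincar\'e pair to its boundary. Since $2$ is invertible, the class of a Poincar\'e complex is determined by the homotopy class of its duality map.

\proclaim{Lemma 1}
Let $C$ be a controlled chain complex of finite length. Suppose that each neighborhood $U$ of a point of $V$ contains another one, $U'$, such that every finite cycle in $U'$ bounds in $U$. Then the germ of $C$ at $V$ is contractible.
\endproclaim

\demo{Proof}
We define a contraction $s$ by induction on the degree. For a basis element $x$ near $V$, let $s(x)$ be a chain bounding the cycle $x-s\partial x$, chosen in a ball about $x$ of at most twice the infimal radius. Put $s(x)=0$ if there is no such chain, or if the radius exceeds the distance from $x$ to $A\setminus V$. The radius tends to $0$ as $x$ approaches a point of $V$. So $s$ is controlled, and it is a contraction near $V$. \qed
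\enddemo

Let $V$ be an oriented generalized $n$-manifold and put $A=V^+$. (If $V$ is compact and $n>0$, the extra point may be omitted.) Up to controlled homotopy equivalence, $P$ is a complex with a null family of cells. We have $H^{n+1}_c(P)=H^n_c(V)$ and $H^{n+2}_c(P)=0$. Hence $\deg$ determines a locally finite $(n+1)$-cycle of $P$, up to homology, and a controlled cap product
$$\varphi_P:C^{n+1-*}_c(P)\to C_*(P).$$
By (G1), (G2) and (P1), the homology of the source near a point of $V$ is pro-isomorphic to $\RR$ in degree $0$. By (P2) the same holds for the target, and $\varphi_P$ matches the two. Lemma 1 applies to the cone of $\varphi_P$, so we obtain a class $[V]\in h_n(V)$.

This class is natural in the following sense. Suppose that $g:V^+\to V'{}^+$ is a pointed map and that $g^{-1}(V')\to V'$ is acyclic and preserves orientation. Then $g_*[V]=[V']$. Indeed, the extension of $g$ to the telescopes preserves the fundamental cycles. The neighborhoods of an acyclic point inverse in the ANR $\overline P$ have pro-trivial reduced homology, and removing the $Z$-set $A$ does not change this. So the extension is an equivalence at $V'$ by Lemma 1. In particular, $[V]$ restricts to $[U]$ for every open set $U\subset V$.

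\proclaim{Proposition 2}
For a connected oriented generalized $n$-manifold $V$, $n\geq 1$, there is a unique integer $i(V)$ such that
$$p_*[U]=i(V)\deg(p)\,[\RR^n]$$
for every open set $U\subset V$ and every proper map $p:U\to\RR^n$. It is independent of the orientation and has the following properties.
\roster
\item"(I)" It is unchanged on passing to a connected open subset, and it equals $1$ for manifolds.
\item"(II)" It is preserved by acyclic maps of generalized manifolds.
\item"(III)" If $n\geq 2$ and a closed subset $N\subset V$ is a connected orientable generalized $(n-1)$-manifold, then $i(N)=i(V)$.
\endroster
\endproclaim

\demo{Proof}
Consider first a hypersurface $N$ as in (III). Replace $V$ by a small connected neighborhood of a point of $N$ which meets $N$ in a connected set. By (G2) we may assume that $H^{n-1}_c(V)\to H^{n-1}_c(N)$ is zero. The exact sequence
$$0\to H^{n-1}_c(N)\to H^n_c(V\setminus N)\to H^n_c(V)\to 0$$
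shows that $V\setminus N$ has two components $V_\pm$, and that a generator of the first group maps to $(1,-1)$.

Let $U$ run through the neighborhoods of any point of $N$. By (G1), (G2) and the five lemma, the corresponding sequences for $U$ are pro-isomorphic to this one, and $H^q_c(U\setminus N)$ is pro-zero for $q\neq n$. Hence $H^*_c(U\cap F)$ is pro-zero, where $F=V_+\cup N$.

Let $(P,Q)$ be a pair of telescopes for $(F^+,N^+)$. Near points of $N$ both sides of the cap product $C^{n+1-*}_c(P)\to C_*(P,Q)$ are locally acyclic, by (P1) and (P2). By Lemma 1, $(P,Q)$ is a Poincar\'e pair at $F$. Thus the connecting homomorphism sends $[V_+]$ to $[N]$. Applied to $\RR^{n-1}\subset\RR^n$, this shows inductively that $[\RR^n]$ generates $h_n(\RR^n)$.

A map $p$ as in the statement is the same as a pointed map $V^+\to S^n$. By Hopf's theorem these are classified up to homotopy by their degrees, and every degree occurs. A map of degree $d$ is homotopic to a map of degree $1$ followed by a self-map of $S^n$ of degree $d$. This proves the formula. Properties (I) and (II) follow from naturality.

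For (III), extend a degree one map $N^+\to S^{n-1}$ to $F^+\to D^n$. The induced map $F^+/N^+\to S^n$ has degree one. Naturality of the connecting homomorphism gives $i(V_+)=i(N)$. \qed
\enddemo

\head \S 3. The signature matrix\endhead

Fix an even unimodular form $E=\theta+\theta^t$ over $\ZZ$. Let $W$ be an oriented triangulated PL $4$-manifold without boundary. In \S\S 3 and 4 the {\it distance} between two points of $W$ is the least number of simplices in a connected union of simplices containing both.

The matrix below is a free and local version of Ranicki's instant surgery obstruction (\cite{Ran1, I.4.3}). Explicit forms of this kind over tori were studied by Mio and Ranicki \cite{MR}.

\proclaim{Lemma 3}
There is a universal constant $c$ for which the following holds. There are a set $I$, a locally finite family of points $w_a\in W$, $a\in I$, and a symmetric integer matrix $\lambda=(\lambda_{ab})_{a,b\in I}$ such that:
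\roster
\item"(I)" $\lambda$ has an integer inverse, and the $(a,b)$-entries of $\lambda$ and $\lambda^{-1}$ vanish unless $w_a$ and $w_b$ are within distance $c$.
\item"(II)" The row of $a$ depends only on the triangulation and on auxiliary choices within distance $c$ of $w_a$. Choices made on a part of $W$ extend over any larger part.
\item"(III)" $\lambda$ is the symmetrization of a quadratic form which is cobordant to the product of $E$ with the symmetric Poincar\'e complex of $W$. This holds with any control for which the simplices are null.
\endroster
On a regular covering everything can be chosen equivariantly.
\endproclaim

\demo{Proof}
Order the vertices and let $\varphi_0:C^{4-*}_c(W)\to C_*(W)$ be the cap product with the fundamental cycle. Its source is the cellular chain complex of the dual cell decomposition.

The triangulation and the dual decomposition have a common barycentric subdivision. By the acyclic carrier theorem, both subdivision maps are chain equivalences, with inverses and homotopies carried by closed cells. The resulting equivalence from dual to simplicial chains is carried by closed stars. So are $\varphi_0$ and its dual $T\varphi_0$. Hence these three maps are homotopic, by homotopies carried by closed stars. All these data are chosen cell by cell. Together with the ordering they are the auxiliary choices.

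Put $C=E\otimes C_*(W)$ and
$$\varphi=\theta\otimes\varphi_0+\theta^t\otimes T\varphi_0:C^{4-*}\to C_*.$$
This map is self-dual and homotopic to $E\otimes\varphi_0$. Its cone $D$, with $D_r=C^{5-r}\oplus C_r$, therefore has a contraction $s_r:D_r\to D_{r+1}$, given by a fixed formula in the chosen data. We have $D_2=D_3^*$, where duals are taken with finite supports. After a change of sign on $C^3$, the differential $D_3\to D_2$ is the symmetric matrix
$$A=\pmatrix\varphi&\partial\\ \partial^t&0\endpmatrix .$$
Write $d_r:D_r\to D_{r-1}$ for the other differentials. Then $Ad_4=0$, $d_4d_5=0$ and
$$s_4d_5=1,\qquad d_5s_4+s_3d_4=1,\qquad d_4s_3+s_2A=1.$$

Let $I$ be the standard basis of $D_3\oplus D_5\oplus D_4^*$, each element located at the barycenter of its simplex. Define
$$\lambda(x,y,u)=(Ax+s_3^tu,\ d_5^tu,\ s_3x+d_5y).$$
This matrix is symmetric. If $\lambda(x,y,u)=(\alpha,\beta,\gamma)$, then
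$$u=d_4^t\alpha+s_4^t\beta,\qquad x=d_4\gamma+s_2(\alpha-s_3^tu),\qquad y=s_4(\gamma-s_3x).$$
This is a left inverse, and its transpose is a right inverse. All the formulas are sums of composites of a bounded number of maps carried by stars. This gives (I) and (II).

The matrix $\lambda$ is the symmetrization of its block upper triangular part, with $\theta\otimes\varphi_0$ in place of $\varphi$. The direct summand $R=d_4D_4\oplus D_5$ is a sublagrangian, and $R^\perp=D_3\oplus D_5$. The induced form on $R^\perp/R=\operatorname{coker}d_4$ is the instant surgery obstruction of the product quadratic complex $(C,\theta\otimes\varphi_0)$. It is cobordant to that complex by \cite{Ran1, I.4.3}, which proves (III). \qed
\enddemo

We call $\lambda$ the {\it signature matrix} of $W$.

\head \S 4. The inverse sequence\endhead

Let $M_j$ be a closed connected oriented $3$-manifold with a framed link $\{\gamma_a\mid a\in I_j\}$. Let $Z_j$ be $M_j$ with a $2$-cell $e_a$ attached along each $\gamma_a$, and let $M_{j+1}$ be the result of surgery on the link. There is a surjection
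$$q_j:M_{j+1}\to Z_j.$$
On the link exterior it collapses the boundary meridians to the points of the link. On a new solid torus $D^2\times S^1$ it is the projection to $D^2=e_a$. The mapping cylinder of $q_j$ is the trace $W_j$ of the surgery. The cylinder over the preimage of an interior point of $e_a$ is a cocore of the handle.

Every point inverse of $q_j$ is a point or a circle. Therefore:
\roster
\item"$(*)$" if $G\subset Z_j$ is connected, any two points of $q_j^{-1}(G)$ can be joined by a path whose image lies arbitrarily close to $G$.
\endroster

We start with a point $Z_0$, the sphere $M_1=S^3$ and the cone $W_0=D^4$. Suppose that links are chosen for all $j\geq 1$ and that each $q_j$ is extended to $f_j:Z_{j+1}\to Z_j$. Then the telescope $P$ of the maps $f_j$ contains the open $4$-manifold $W=\bigcup W_j$, and
$$P=W\cup\bigcup_a B_a .$$
Here $B_a$, for $a\in I_{j+1}$, is the cylinder over $e_a$. It is a $3$-cell attached along the singular sphere
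$$S_a=e_a\cup(\gamma_a\times[0,1])\cup f_j(e_a)\subset W.$$
Let $Y$ be the inverse limit of the $Z_j$, so that $\overline P=P\cup Y$.

\proclaim{Proposition 4}
One can choose the links, the maps $f_j$ and a triangulation of $W$ so that $\bigcup I_j$ is the index set of the signature matrix $\lambda$ of $W$, and
\roster
\item"(I)" $S_a\cdot S_b=\lambda_{ab}$ for all $a$ and $b$;
\item"(II)" the simplices of $W$ and the sets $B_a\cup\{w_a\}$ form null families in $\overline P$.
\endroster
\endproclaim

\demo{Proof}
As each $P_j$ is constructed, we give it a metric for which $P_j\to P_{j-1}$ does not increase distances. Write $|G|_j$ for the diameter of $r_j(G)$, and put $\varepsilon_j=2^{-j}$. A family is null in $\overline P$ if its sizes $|\cdot|_j$ tend to $0$ for each fixed $j$.

At the beginning of step $j$ we have $P_j$, $W_j$, a triangulation of $W_0\cup\dots\cup W_{j-1}$, and the sets $I_1,\dots,I_j$. The step triangulates $W_j$ and produces the link in $M_{j+1}$ and the map $f_j$. For $j=0$, everything with index $j-1$ is omitted.

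{\it The triangulation.} Triangulate $W_j$, extending the triangulation of $M_j$, so that:
\roster
\item"(T1)" every simplex $\sigma$ satisfies $|\sigma|_{j-1}<\varepsilon_{j-1}$;
\item"(T2)" the simplices within distance $5c$ of $M_{j+1}$ miss $Z_j$ and satisfy $|\sigma|_j<\varepsilon_j$.
\endroster
The simplices of $M_j$ satisfy (T1), by (T2) of the preceding step. So both conditions hold after a sufficiently fine subdivision relative to $M_j$.

Let $N_j$ be the union of the simplices in (T2). Define
$$\rho_j:N_{j-1}\cup W_j\to Z_j$$
to be the cylinder retraction on $W_j$, and the projection to $M_j$ along the cylinder lines on $N_{j-1}$. Then $r_{j-1}\rho_j=r_{j-1}$.

Let $I_{j+1}$ consist of the indices not used so far which are located in $W_0\cup\dots\cup W_j$ at distance more than $c$ from $M_{j+1}$. They lie in $W_j$ or within distance $c$ of $M_j$. By Lemma 3(II) their rows of $\lambda$ can now be fixed. Suppose that $a\in I_{j+1}$, that $b$ is an earlier index, and that $\lambda_{ab}\neq 0$. Then $w_b$ is within distance $2c$ of $M_j$, and hence $b\in I_j$.

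{\it The link.} For each $a\in I_{j+1}$ we construct a curve $\gamma_a\subset M_{j+1}$ and a singular disk $\Delta_a$ in $W_j$ bounded by it. We define $f_j$ on $e_a$ to be $\rho_j\circ\Delta_a$. Then $S_a$ is homotopic to $e_a\cup\Delta_a$, and $r_j(B_a)=\rho_j(\Delta_a)$. We shall maintain the estimates
\roster
\item"(S1)" $|B_a\cup\{w_a\}|_{j-1}\leq 10c\,\varepsilon_{j-1}$;
\item"(S2)" $|B_a\cup\{w_a\}|_j\leq 3c\,\varepsilon_j$ if $w_a$ is within distance $2c$ of $M_{j+1}$.
\endroster

Choose $x_a\in q_j^{-1}(\rho_j(w_a))$. Begin with disjoint disks $\Delta_a\subset M_{j+1}$, very small and very close to the points $x_a$. Whenever $\lambda_{ab}\neq 0$ with $b\in I_j\cup I_{j+1}$, join $w_a$ to $w_b$ by a path $\alpha_{ab}$ in at most $c$ simplices. This path lies in $N_{j-1}\cup W_j$. We now make three kinds of changes.

First let $b\in I_j$. The points $\rho_j(w_b)$ and $x_b$ lie in the same point inverse of $q_{j-1}$. Let $G_{ab}\subset Z_j$ be the union of $\rho_j(\alpha_{ab})$, this point inverse, a short arc from $x_b$ to $\gamma_b$, and the cell $e_b$. This set is connected. By (T1), and by (T2) and (S2) of the preceding step,
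$$|G_{ab}|_{j-1}<5c\,\varepsilon_{j-1}.$$
By $(*)$ there are arcs in $M_{j+1}$, lying over a small neighborhood of $G_{ab}$, from $\partial\Delta_a$ to the boundaries of $|\lambda_{ab}|$ parallel cocores of the handle $b$. Add these cocores, suitably oriented, to $\Delta_a$ by thin bands along the arcs. A cocore meets $S_b$ once and misses all other earlier spheres. So we obtain $S_a\cdot S_b=\lambda_{ab}$ for all earlier $b$. Using distinct cocores, and general position for the arcs, we keep the disks $\Delta_a$ disjoint.

Next let $a\neq b$ both lie in $I_{j+1}$. By $(*)$ there is an arc from $\partial\Delta_a$ to $\partial\Delta_b$ lying over a small neighborhood of $\rho_j(\alpha_{ab})$. The disks meet $M_{j+1}$ in a thin neighborhood of a graph, so the interior of the arc can avoid them. Along the arc, band $\Delta_a$ to $|\lambda_{ab}|$ small meridian disks of $\partial\Delta_b$. Each such clasp changes $S_a\cdot S_b$ by $\pm1$, with the sign we wish, and changes no other off-diagonal intersection number. We do this once for each unordered pair.

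Finally put $\gamma_a=\partial\Delta_a$, and choose its framing so that $S_a\cdot S_a=\lambda_{aa}$.

The set $\rho_j(\Delta_a)$ lies as close as we like to a union of sets $G_{ab}$ and $\rho_j(\alpha_{ab})$, all of which contain $\rho_j(w_a)$. This gives (S1). If $w_a$ is within distance $2c$ of $M_{j+1}$, then all the paths $\alpha_{ab}$ lie in $N_j$ and no index $b\in I_j$ occurs. So (T2) gives (S2), and the step is complete.

Assertion (I) holds by construction, and (II) follows from (T1) and (S1). \qed
\enddemo

\head \S 5. Proof of Theorem 2\endhead

Choose $E$ with $\sgn E=-8k$, and let $Y$ be the limit given by Proposition 4. It is compact and $\dim Y\leq 3$.

By a null family of homotopies we may regard the maps $S_a$ as cellular. A finite $p$-cochain of $P$ is then a pair $(u,m)$. Here $u\in C^p_c(W)$, and $m$ is a finitely supported integer vector on $I$, which is present only for $p=3$. The coboundary is
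$$\delta(u,m)=\bigl(\delta u,\ (u(S_a))_{a\in I}\bigr).$$

\proclaim{Lemma 5}
Let $x=(u,m)$ be a finite $p$-cocycle of $P$. If the cycle $u\cap[W]$ bounds in $P$, then $x$ is the coboundary of a finite cochain. If $x$ and the bounding chain lie sufficiently near a point $y\in Y$, this cochain can be found in a prescribed neighborhood of $y$.
\endproclaim

\demo{Proof}
The cycle $u\cap[W]$ is homologous in $W$ to a finite sum $\sum n_aS_a$, where $n=0$ unless $p=2$. If $p=2$, the cocycle condition gives
$$0=u(S_b)=\sum_a n_a\,S_a\cdot S_b=(\lambda n)_b\qquad\text{for all }b,$$
so again $n=0$. Thus $u\cap[W]$ bounds in $W$. By Poincar\'e duality, $u=\delta v$ for a finite cochain $v$ of $W$.

After subtracting $\delta(v,0)$ we may assume that $x=(0,m)$ and $p=3$. Put $n=\lambda^{-1}m$, and let $v'$ be a finite cocycle of $W$ dual to $\sum n_aS_a$. Then $\delta(v',0)=(0,\lambda n)=x$.

For the local statement, apply duality in the open manifolds $U\cap W$, where $U$ is a small neighborhood of $y$. By Proposition 4(II) and Lemma 3(I), the cells of $P$ are null and $\lambda^{-1}$ is controlled. So each of the finitely many operations above keeps the supports near $y$. \qed
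\enddemo

{\it The space $Y$ is a generalized manifold.} Define $\deg$ to be the composite
$$H^3(Y)\to H^4_c(P)\to H^4_c(W)\cong\ZZ .$$
Let $O\subset Z_j$ be open and nonempty. Since $q_j$ is onto, $T(O)$ meets $W$. Hence $H^3_c(T(O)\cap Y)\cong H^4_c(T(O)\cap P)$ maps onto $\ZZ$. This is (G1).

Let $(u,m)$ be a finite $p$-cocycle near $y\in Y$, where either $p\neq 4$ or the degree is zero. By (P2), $u\cap[W]$ bounds in $P$ near $y$. By Lemma 5 the cocycle is a coboundary near $y$. In view of (P1), this is (G2).

Since $P$ and $\overline P$ are contractible, the same argument without control shows that $\widetilde H^q(Y)\cong H^{q+1}_c(P)$ is $\ZZ$ for $q=3$ and zero otherwise.

{\it The index of $Y$.} The simplices of $W$ are null, so its real chain complex is a controlled Poincar\'e complex. Let $\omega\in h_3(Y)$ be its class.

The inclusion $\iota:W\to P$ carries $[W]$ to the fundamental cycle of $P$, so $\varphi_P\simeq\iota\varphi_W\iota^*$. Both duality maps are equivalences. As for any degree one map, the right inverse $\varphi_W\iota^*\varphi_P^{-1}$ splits $C_*(W)$ as the orthogonal sum of $C_*(P)$ and the homotopy fiber of $\iota$. This fiber is concentrated in degree $2$, with the basis $S_a$. Its form is the intersection matrix $\lambda$.

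Since the sets $B_a\cup\{w_a\}$ are null, it does not matter whether the basis element $a$ is located at $B_a$ or at $w_a$. Thus Lemma 3(III) gives
$$\omega=[Y]+[\lambda]=[Y]+(\sgn E)\,\omega,\qquad\text{i.e.}\qquad [Y]=(1+8k)\,\omega.\tag 1$$

It remains to evaluate $\omega$. Put $W_+=W_1\cup W_2\cup\cdots$. Let $p:W_+\cup Y\to S^3$ be $r_1$ followed by a retraction $Z_1\to M_1=S^3$. Let $\ell:W_+\to[1,\infty)$ be a proper PL function with $\ell^{-1}(1)=M_1$. The $5$-manifold
$$\{(w,t)\in W_+\times\RR\mid t\geq\ell(w)\}$$
maps properly to $S^3\times[1,\infty)$ by $(w,t)\mapsto(p(w),t)$. Its boundary is the union of a copy of $W_+$ and of $M_1\times[1,\infty)$, and on the latter the map is the identity. Triangulate it so finely that the images of the simplices are null in $S^3\times[1,\infty]$. This cobordism shows that $p|_Y$ has degree one and that $p_*\omega=[S^3]$.

By (1) we get $p_*[Y]=(1+8k)[S^3]$. Restricting to $\RR^3\subset S^3$ gives $i(Y)=1+8k$. \qed

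\head \S 6. Proof of Theorem 3\endhead

We replace the initial ball $W_0$ of \S 4 by a noncompact manifold adapted to $X$. Put $\Lambda=\ZZ\pi$. Homology and intersection numbers are now taken over $\Lambda$, and $K(N)$ denotes the kernel of $H_2(N)\to H_2(X)$.

{\it Step 1. The obstruction.} Let $f:M\to X$ be the given normal map, with $M$ connected. By the Atiyah-Hirzebruch spectral sequence, $H_3(X,\LL)$ is generated by the product of $E_8$ with $[M\to X]$ and by the products of the Arf form with loops in $X$. Assembly takes these to the products of the forms with the corresponding symmetric signatures $\sigma^*$ (cf. \cite{Ran2}).

Every loop in $X$ is represented by a circle in $M$. Replace its neighborhood $S^1\times D^2$ by the product of $S^1$ with a punctured torus carrying the Lie framing. This adds the corresponding Arf term to the obstruction. It does not change $\sigma^*(M)$, since $\Omega_3(X)=H_3(X;\ZZ)$. So we may assume that
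$$\sigma(f)=E\otimes\sigma^*(M)$$
for some even unimodular form $E$.

{\it Step 2. A periodic model.} Do normal surgery on circles in $M\times\{1\}\subset M\times S^1$ to obtain a $2$-connected normal map $N\to X\times S^1$. Then $N$ is the double of the trace of a surgery on a link in $M$.

By the product formula (\cite{Ran1, II, \S 8}), the kernel form of $N$ represents $E\otimes\sigma^*(M\times S^1)$ in $L_4^h(\ZZ[\pi\times\ZZ])$. By Lemma 3(III), so does the equivariant signature matrix $\lambda^0$ of $M\times S^1$. After further trivial surgeries, the kernel form is therefore isometric to the sum of $\lambda^0$ and a hyperbolic form.

Let $\overline N$ be the infinite cyclic cover of $N$. The $\Lambda$-module $K(\overline N)$ is free on a translation invariant family of spheres $S_a$. Their intersection matrix is the signature matrix of $M\times\RR$, plus orthogonal hyperbolic pairs. Each index has a height in $\RR$, and we give the two members of a hyperbolic pair the same height. Let $K_m$ be the span of the spheres of height at most $m$.

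{\it Step 3. Cutting the model.} The manifold $\overline N$ is built, in either direction, from $2$-handles only. Let $\overline N_n$ be its part to the left of the $n$-th copy of $M$. Then $\pi_1(\overline N_n)=\pi$, and there is an exact sequence
$$0\to K(\overline N_0)\to K(\overline N)\to H_2(\overline N,\overline N_0)\to 0 .$$
The last module is free on the handles to the right of $\overline N_0$.

The coordinates of an element of $K(\overline N)$ are its intersections with the dual basis, which is also translation invariant. Hence
$$K(\overline N_0)\subset K_m\subset K(\overline N_n)$$
for suitable $m$ and $n$. Since $K(\overline N)/K_m$ is free, $Q=K_m/K(\overline N_0)$ is a direct summand of the finitely generated free module $H_2(\overline N_n,\overline N_0)$. Let $Q'$ be a complement.

As $\widetilde K_0(\Lambda)=0$, both $Q$ and $Q'$ are stably free. Add finitely many summands $S^2\times S^2$ between $\overline N_0$ and $\overline N_n$, and count some of the new hyperbolic pairs in $Q$ and $K_m$, and the others in $Q'$. In this way we make $Q$ and $Q'$ free. After enlarging $Q'$ and changing its basis, their joint basis differs from the handle basis by an elementary matrix. Since $\pi_1(M)\to\pi$ is onto, this matrix is realized by handle slides.

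Let $W_0$ be the union of $\overline N_0$ and the handles which span $Q$, and put $M_1=\partial W_0$. Then $\pi_1(W_0)=\pi$, the map $M_1\to X$ has degree one, and $K(W_0)=K_m$. Denote the basis of $K_m$ by $\{S_a\mid a\in I_0\}$. We need two properties of $W_0$.
\roster
\item"(I)" Any finitely supported list of intersection numbers with the $S_a$, $a\in I_0$, is realized by a singular disk in $(W_0,M_1)$.
\item"(II)" Let $R$ be $W_0$ with $3$-cells attached along the $S_a$, $a\in I_0$. Then $R\to X$ is a homotopy equivalence and $H^*_c(R;\Lambda)=0$.
\endroster

For (I), the list is realized by an element of $K(\overline N)$, by unimodularity. Hence it is realized by a class in $H_2(W_0,M_1)$. The pair is $1$-connected, so this class is represented by a disk.

For (II), the homology kernels of $W_0\to X$ vanish outside degree $2$, as do those of $\overline N\to X$. This gives the equivalence. The end of $R$ is an end of the infinite cyclic cover of a finite complex, namely $N$ with $3$-cells attached along the kernel basis. That complex is homotopy equivalent to $X\times S^1$. So $H^*(R;\Lambda)$ maps isomorphically to the cohomology of the end, and $H^*_c(R;\Lambda)=0$.

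{\it Step 4. The inverse sequence.} Let $W_0'$ be the union of $M\times(-\infty,m']$, for $m'$ much larger than $m$, and an oriented cobordism over $X$ from $M$ to $M_1$. Triangulate it, keeping the periodic triangulation and auxiliary choices on the first part. Arrange that the simplices within distance $5c$ of $M_1$ lie in a collar. We shall realize the equivariant signature matrix of
$$W'=W_0'\cup W_1\cup W_2\cup\cdots,$$
plus the hyperbolic pairs in $I_0$, as the intersection matrix of spheres in
$$W=W_0\cup W_1\cup W_2\cup\cdots .$$
Call this invertible matrix $\lambda$. Its entries on $I_0$ are already realized.

Let $I_1$ be the finite set of the remaining indices of $W_0'$ at distance more than $c$ from $M_1$. For $a\in I_1$, property (I) gives a disk $\Delta_a$ in $W_0$ having the required intersections with the spheres indexed by $I_0$. We may assume that the boundaries form a link. Clasps and framings, as in \S 4, correct the intersections among the spheres $S_a=e_a\cup\Delta_a$. This is possible because $\pi_1(M_1)\to\pi$ is onto and $\lambda$ is even. We obtain $Z_1$ and $W_1$, and we extend the map to $X$ over $e_a$ by means of $\Delta_a$.

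Now perform the steps $j\geq 1$ of Proposition 4. We choose the paths and arcs equivariantly in the $\pi$-covers, where $(*)$ still holds. Sizes are measured downstairs, in the telescope of $\{pt\}\leftarrow Z_1\leftarrow Z_2\leftarrow\cdots$. For $j=1$ the sizes $|\cdot|_0$ vanish, so no estimate is needed for the disks just chosen. In that step $\rho_1$ is the collar projection on $N_0\subset W_0'$, and the arcs leading to cocores may be arbitrary.

Let $Y$ be the inverse limit and let $P=W\cup\bigcup B_a$ have one $3$-cell for each sphere $S_a$. Near $Y$ this is the telescope. The local argument of \S 5 therefore shows that $Y$ is a generalized $3$-manifold.

{\it Step 5. The cohomology of $Y$.} The space $P\cup Y$ is properly homotopy equivalent to $R$. By (II), we obtain a map $g:P\cup Y\to X$ which is a homotopy equivalence on $P$, and $H^*_c(P\cup Y;\Lambda)=0$. Consider
$$H^q(X;\Lambda)@>g^*>>H^q(Y;\Lambda)@>\delta>>H^{q+1}_c(P;\Lambda)@>\cap[W]>>H_{3-q}(P;\Lambda)\cong H_{3-q}(X;\Lambda).$$
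The map $\delta$ is an isomorphism. The map $\cap[W]$ is injective by the proof of Lemma 5, applied in the $\pi$-cover. Up to sign, the composite is the cap product with $g_*[M_1]=[X]$, which is an isomorphism. Hence $g^*$ is an isomorphism. \qed

\remark{Remarks}
\roster
\item"(I)" Property $(*)$ is what makes dimension $3$ accessible. It takes the place of $UV^1$-approximation, and it suffices because linking numbers are changed along arcs.
\item"(II)" The circles among the point inverses of $q_j$ create new small loops at every stage. Lemma 5 controls them in homology only. This is why the method does not yield ANR's.
\endroster
\endremark

\Refs
\widestnumber\key{BFMW}

\ref\key Bor\by A. Borel et al.\book Seminar on transformation groups\bookinfo Ann. of Math. Studies 46\publ Princeton Univ. Press\yr 1960\endref

\ref\key Bre\by G. E. Bredon\book Sheaf theory\bookinfo 2nd ed.\publ Springer\yr 1997\endref

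\ref\key BFMW\by J. Bryant, S. Ferry, W. Mio and S. Weinberger\paper Topology of homology manifolds\jour Ann. of Math.\vol 143\yr 1996\pages 435--467\moreref\paper Erratum\jour Ann. of Math.\vol 200\yr 2024\endref

\ref\key CP\by G. Carlsson and E. K. Pedersen\paper Controlled algebra and the Novikov conjectures for $K$- and $L$-theory\jour Topology\vol 34\yr 1995\pages 731--758\endref

\ref\key FLW\by S. Ferry, W. L\"uck and S. Weinberger\paper On the stable Cannon conjecture\jour J. Topol.\vol 12\yr 2019\pages 799--832\endref

\ref\key FQ\by M. H. Freedman and F. Quinn\book Topology of $4$-manifolds\publ Princeton Univ. Press\yr 1990\endref

\ref\key HR\by F. Hegenbarth and D. Repov\v s\paper Controlled homotopy equivalences and structure sets of manifolds\paperinfo arXiv:1409.2970\endref

\ref\key Jak\by W. Jakobsche\paper Homogeneous cohomology manifolds which are inverse limits\jour Fund. Math.\vol 137\yr 1991\pages 81--95\endref

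\ref\key Kra\by J. Krasinkiewicz\paper On a method of constructing ANR-sets. An application of inverse limits\jour Fund. Math.\vol 92\yr 1976\pages 95--112\endref

\ref\key MR\by W. Mio and A. Ranicki\paper The quadratic form $E_8$ and exotic homology manifolds\jour Geom. Topol. Monogr.\vol 9\yr 2006\pages 33--66\endref

\ref\key Qu1\by F. Quinn\paper An obstruction to the resolution of homology manifolds\jour Michigan Math. J.\vol 34\yr 1987\pages 285--291\endref

\ref\key Qu2\by F. Quinn\paper Problems on homology manifolds\paperinfo arXiv:math/0310277\endref

\ref\key Ran1\by A. Ranicki\paper The algebraic theory of surgery I, II\jour Proc. London Math. Soc.\vol 40\yr 1980\pages 87--192, 193--283\endref

\ref\key Ran2\by A. Ranicki\book Algebraic $L$-theory and topological manifolds\publ Cambridge Univ. Press\yr 1992\endref

\ref\key Wil\by R. L. Wilder\book Topology of manifolds\bookinfo Amer. Math. Soc. Colloq. Publ. 32\yr 1949\endref

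\endRefs
\enddocument
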